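\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Class}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\YY}{\mathcal{Y}}
\DeclareMathOperator{\link}{link}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title{Anosov flows can have zero helicity in dimension 3}
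\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct volume preserving Anosov flows with zero helicity on closed 3-manifolds, which solves a problem left open by Ceki\'c and Paternain. Every transitive, homologically full Anosov flow which is not $\RR$-covered is orbit equivalent to such a flow. We use linking numbers of periodic orbits to characterize the orbit equivalence classes in which the helicity can vanish, with or without an invariant volume. In the class of a geodesic flow, it vanishes for some dissipative flows and for no volume preserving flow.
\end{abstract}

\section*{Introduction}

Let $X$ be a vector field on a closed oriented 3-manifold $M$, preserving a positive volume form $V$. It is said to be null-homologous when the closed form $\omega=\iota_XV$ has a primitive $\alpha$. Its \emph{helicity} is then the number
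$$\HH(\omega)=\int_M\alpha\wedge\omega.$$
Arnold \cite{Arnold} interpreted it as the average linking number of two orbits. For hyperbolic flows, Contreras \cite{Contreras} and Coles--Sharp \cite{CS} related such averages to the linking numbers of periodic orbits. For non-singular flows, Edtmair and Seyfaddini \cite{ES} proved that the helicity is invariant under volume preserving topological conjugacy.

For an Anosov flow, the vanishing of the helicity has a spectral meaning. Dyatlov and Zworski \cite{DZ} proved that a Reeb-Anosov flow has exactly $b_1(M)$ independent resonant 1-forms at zero in the kernel of $\iota_X$. They deduced that its Ruelle zeta function has order $b_1(M)-2$ at zero, when the foliations are orientable. Ceki\'c and Paternain \cite[Theorem 1.2]{CP20} counted these forms for all volume preserving Anosov flows. There are $b_1(M)-1$ of them if $\omega$ is not exact, $b_1(M)$ if the helicity is not zero, and $b_1(M)+1$ if it is zero. They pointed out that no example of the last case was known. In \cite{CP22} they extended the helicity to dissipative Anosov flows, using the two SRB measures, and studied the local structure of its zero set. Whether that set is empty was again left open, both with and without an invariant volume.

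Recall that a flow is \emph{homologically full} when each class in $H_1(M,\ZZ)$ contains a periodic orbit. By a theorem of Sharp \cite{Sharp}, this is necessary for the helicity to be defined. Following Barbot \cite{Barbot} and Fenley \cite{Fenley}, an Anosov flow is either orbit equivalent to a suspension, or $\RR$-covered and (positively or negatively) skewed, or not $\RR$-covered. Our main result concerns the last family.

\begin{maintheorem}\label{thmA}
Let $\phi$ be a transitive and homologically full Anosov flow on a closed oriented 3-manifold. Suppose that $\phi$ is not $\RR$-covered. Then $\phi$ is orbit equivalent to a smooth volume preserving Anosov flow with zero helicity. It is also orbit equivalent to such flows with positive helicity and with negative helicity.
\end{maintheorem}

Anosov flows on hyperbolic 3-manifolds are transitive and homologically full \cite{MartyIII}, and Bonatti and Iakovoglou \cite{BI} constructed some which are not $\RR$-covered. Together with \cite[Theorem 1.2 and Section 1.1]{CP20}, this gives the following.

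\begin{maincorollary}\label{corB}
There exist smooth volume preserving Anosov flows with zero helicity on closed hyperbolic 3-manifolds $M$. They have $b_1(M)+1$ independent resonant 1-forms at zero in the kernel of $\iota_X$. Replacing $M$ by a double cover if needed, their foliations are orientable, and then the Ruelle zeta function of every smooth time change has order at least $b_1(M)-1$ at zero.
\end{maincorollary}

\paragraph{A criterion.}
Theorem \ref{thmA} comes from a criterion which applies to every transitive flow. A \emph{positive multi-orbit} is a finite sum of periodic orbits with non-negative real coefficients. Two null-homologous multi-orbits have a linking number $\link(\Gamma,\Gamma')$, where common orbits are separated by pushing along their stable leaves. We call $\slk(\Gamma)=\link(\Gamma,\Gamma)$ the \emph{self-linking number} of $\Gamma$.

\begin{maintheorem}\label{thmC}
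Let $\phi$ be a transitive and homologically full Anosov flow on a closed oriented 3-manifold. Let $\Gamma$ and $\Gamma'$ range over its null-homologous positive multi-orbits.
\begin{enumerate}
\item The flow $\phi$ is orbit equivalent to a smooth volume preserving Anosov flow with zero helicity if and only if $\slk(\Gamma)$ takes a positive and a negative value.
\item It is orbit equivalent to a smooth Anosov flow, possibly dissipative, with zero helicity if and only if $\link(\Gamma,\Gamma')$ takes a positive and a negative value.
\end{enumerate}
In each of the two settings, if zero helicity occurs then both signs occur.
\end{maintheorem}

So the only obstruction in the dissipative setting is a non-strict form of the right-handedness or left-handedness of Ghys \cite{Ghys09}. The two criteria differ on the most classical example.

\begin{maintheorem}\label{thmD}
The geodesic flow of a closed oriented hyperbolic surface is orbit equivalent to a smooth dissipative Anosov flow with zero helicity, and to no volume preserving one.
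\end{maintheorem}

Other Reeb-Anosov flows do satisfy the first criterion. Example \ref{exSurgery} gives explicit ones on graph manifolds. Outside graph manifolds, they all satisfy it in a finite cover.

\begin{maintheorem}\label{thmE}
Let $\phi$ be a transitive and homologically full Anosov flow on a closed oriented 3-manifold with positive simplicial volume. Then the lift of $\phi$ to some finite cover is orbit equivalent to a smooth volume preserving Anosov flow with zero helicity.
\end{maintheorem}

Table \ref{table} sums up the signs which occur in an orbit equivalence class. Its fourth line contains the geodesic flows of hyperbolic surfaces. By a theorem of Dehornoy \cite{Deh17}, its last line contains those of hyperbolic spheres with three cone points, for the suitable orientation.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
Transitive Anosov flow & Volume preserving & All flows\\
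\hline
not homologically full & undefined & undefined\\
homologically full, not $\RR$-covered & $-,0,+$ & $-,0,+$\\
positively skewed, some $\slk<0$ & $-,0,+$ & $-,0,+$\\
positively skewed, all $\slk\geq0$, some $\link<0$ & $+$ & $-,0,+$\\
positively skewed, all $\link\geq 0$ & $+$ & $+$\\
\hline
\end{tabular}
\caption{Signs of the helicity in an orbit equivalence class. For negatively skewed flows, reverse all signs.}
\label{table}
\end{table}

\paragraph{Strategy.}
We start from the idea with which Marty \cite{Marty} proved that skewed flows are orbit equivalent to Reeb flows. He extended the linking number continuously to invariant measures. He then observed that a measure carried by periodic orbits can almost be made the invariant volume of an orbit equivalent flow, so that open conditions on linking numbers pass from periodic orbits to volumes. He used this to obtain positive linking. We use it to obtain both signs. For a flow which is not $\RR$-covered, the required multi-orbits come from his characterization of skewed flows and from the minimax theorem.

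Zero helicity is not an open condition, so we have to realize measures along a continuous path of smooth flows. In \cite{Marty} the realization goes through Gibbs measures and a change of differential structure, following Cawley \cite{Cawley} and Asaoka \cite{Asaoka}. We use Asaoka's theorem only once, to get a first invariant volume. After that we add to $\omega$ large multiples of Thom forms of periodic orbits. The result is the slow-down of Katok \cite{Katok}, and his cone computation shows that it is still Anosov. The helicity is then a quadratic polynomial whose leading term is the self-linking number. Slow-downs were used inside the space of Anosov diffeomorphisms by Erchenko \cite{Erchenko}, and Zung \cite{Zung} modified closed 2-forms near periodic orbits to obtain stable Hamiltonian structures.

For dissipative flows, we intersect the stable foliation of one slowed-down flow with the unstable foliation of another. This controls the two SRB measures independently. The model for this step is Ghys's construction of quasi-Fuchsian flows \cite{Ghys92}; see \cite{Cawley,GS} for general results on prescribing the two Jacobians. Theorem \ref{thmE} has a separate perturbative proof, based on Sun's virtual domination theorem.

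For skewed flows our answer is stated in terms of periodic orbits, and we do not have a topological version of it.

\begin{question}
Which hyperbolic 3-manifolds carry an Anosov flow whose null-homologous positive multi-orbits all have non-negative self-linking number?
\end{question}

\tableofcontents

\section{Preliminary}

We fix the notation, state the results we use from \cite{Marty}, and express the helicity as a linking number. The 3-manifold $M$ is closed, connected and oriented. Homology has real coefficients unless specified. Orbit equivalences preserve the orientations of the orbits and of the manifolds.

\subsection{Anosov flows}

A non-singular $\Class^1$ vector field $X$ is Anosov if and only if its linearized flow on $TM/\RR X$ is hyperbolic \cite{Doering}. By structural stability, the ends of a $\Class^1$-continuous path of Anosov vector fields are orbit equivalent. We refer to \cite{FH} for the other standard facts on hyperbolic flows.

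For a smooth field $q$ of quadratic forms on $TM/\RR X$, denote by $\dot q$ its derivative along the linearized flow. We call $q$ a \emph{Lyapunov form} if at every point $q$ is indefinite and $\dot q$ is positive definite.

\begin{lemma}[Lewowicz \cite{Lewowicz}, Wojtkowski \cite{Woj}]\label{lemLyap}
A smooth non-singular vector field on $M$ is Anosov if and only if it admits a Lyapunov form.
\end{lemma}

When $X$ is Anosov, the condition $\dot q>0$ alone forces $q$ to be positive on the unstable direction and negative on the stable one, since these vectors tend to zero in the past and in the future respectively.

A smooth closed 2-form $\omega$ with no zero can be written $\iota_XV$ for any positive volume form $V$. Then $X$ preserves $V$, and changing $V$ only reparametrizes the flow. We say that $\omega$ is \emph{Anosov} when $X$ is, and that $\omega$ \emph{represents} $\phi$ when in addition the flow of $X$ is orbit equivalent to $\phi$.

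\begin{theorem}[Asaoka \cite{Asaoka}]\label{thmAsaoka}
Every transitive Anosov flow in dimension 3 is represented by an Anosov 2-form.
\end{theorem}

\subsection{Linking number of invariant measures}

Let $\phi$ be a transitive Anosov flow, generated by $X$. A \emph{multi-orbit} is a finite sum $\Gamma=\sum a_i\gamma_i$ of periodic orbits with real coefficients. Denote by $\gamma^s$ half the boundary of a thin neighborhood of $\gamma$ in its weak stable leaf, with each component oriented like $\gamma$. For null-homologous multi-orbits, $\link(\Gamma,\Gamma')$ is the usual linking number of $\Gamma$ with $(\Gamma')^s$.

A multi-orbit defines an invariant signed measure $\Leb_\Gamma$, by integration in time. An invariant signed measure $\mu$ has a homology class $[\mu]$, whose value on a closed 1-form $\beta$ is $\int\beta(X)d\mu$. We have $[\Leb_\Gamma]=[\Gamma]$. Denote by $\MM_p(\phi)$ the set of invariant probability measures, and by $\MM_p^0(\phi)$ the subset of null-homologous ones. Both are convex, compact and metrizable for the weak topology.

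An orbit equivalence $h$ from $\psi$ to $\phi$ identifies their transverse measures. It therefore sends a $\psi$-invariant measure $\mu$ to a $\phi$-invariant measure $\Theta_h(\mu)$. For any continuous function $G$ and any $L>0$, we have
\begin{equation}\label{eqTheta}
\int G\,d\Theta_h(\mu)=\int\Big(\frac1L\int_{h(\psi_{[0,L]}(p))}G\,dt\Big)d\mu(p),
\end{equation}
where $dt$ is the time of $\phi$.

\begin{theorem}[Marty \cite{Marty}]\label{thmMarty}
There is a symmetric bilinear form $\link$ on null-homologous invariant signed measures, continuous along weakly convergent sequences, with the following properties.
\begin{enumerate}
\item We have $\link(\Leb_\Gamma,\Leb_{\Gamma'})=\link(\Gamma,\Gamma')$. If $\mu$ does not charge $\Gamma$, then $\link(\Leb_\Gamma,\mu)=\int\beta(X)d\mu$, for any closed 1-form $\beta$ on the blow-up of $M$ along $\Gamma$ which is dual to a 2-chain bounded by $\Gamma$.
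\item The maps $\Theta_h$ preserve homology classes and linking numbers.
\item Every element of $\MM^0_p(\phi)$ is a limit of measures $\Leb_\Gamma$, with $\Gamma$ positive and null-homologous.
\item The boundary of a Birkhoff section links positively with all of $\MM^0_p(\phi)$.
\item The flow is positively skewed if and only if some element of $\MM^0_p(\phi)$ links positively with all of $\MM^0_p(\phi)$. In that case it is homologically full, and it is orbit equivalent to the Reeb flow of a positive contact form.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lemNondeg}
Suppose that $\phi$ is homologically full. For every $\nu\in\MM^0_p(\phi)$ there is $\mu\in\MM^0_p(\phi)$ with $\link(\mu,\nu)\neq0$.
\end{lemma}

\begin{proof}
By Fried \cite{Fried}, the flow has a Birkhoff section $S$. Write $\partial S=\Gamma_1-\Gamma_2$ with $\Gamma_1$ and $\Gamma_2$ positive. After adding to both a periodic orbit of class $-[\Gamma_1]$, they are null-homologous. Since $\Leb_{\partial S}$ links positively with $\nu$, one of the measures $\Leb_{\Gamma_i}$ has non-zero linking number with $\nu$. We normalize it to obtain $\mu$.
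\end{proof}

\subsection{Thom forms and helicity}

A \emph{tube} around a periodic orbit $\gamma$ is a neighborhood with coordinates $(t,z)$, where $z=(x,y)$ lies in a disc and $(t+1,z)$ is identified with $(t,\pm z)$. We require that $\gamma=\{z=0\}$, that $t$ increases along $\gamma$, and that $dt\wedge dx\wedge dy$ is positive. In this article, a \emph{Thom form} of $\gamma$ is a smooth form
$$\tau=f(x^2+y^2)\,dx\wedge dy$$
compactly supported in the tube, with integral 1 on the discs, and with $f$ non-increasing. It is closed and Poincar\'e dual to $\gamma$. In polar coordinates $\tau=d(Fd\theta)$, where the radial function $F$ goes from $0$ to $1/2\pi$.

For $\Gamma=\sum a_i\gamma_i$, choose disjoint tubes and write $\tau_\Gamma=\sum a_i\tau_i$. When $\Gamma$ is null-homologous, $\tau_\Gamma$ has a primitive $\beta$. In the $i$-th tube, we have
\begin{equation}\label{eqBeta}
\beta=a_iFd\theta+c_i\,dt+dg_i
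\end{equation}
for a constant $c_i$ and a function $g_i$.

Denote by $\mu^+$ and $\mu^-$ the SRB measures of a smooth transitive Anosov flow and of its inverse. Suppose that both are null-homologous. Ceki\'c and Paternain \cite{CP22} define the \emph{helicity} of the flow as $\int\alpha(X)d\mu^-$. Here $\alpha$ is any primitive of the current $\iota_X\mu^+$ whose wavefront set is conormal to the weak unstable foliation, and the integral is a pairing of distributions. When the flow preserves a volume $V$ of mass one, we have $\mu^\pm=V$ and this number is $\HH(\iota_XV)$. The next lemma is proven in \cite{Marty} in that case.

\begin{lemma}\label{lemHel}
The primitive $\alpha$ can be taken H\"older continuous, and then $\link(\mu^+,\nu)=\int\alpha(X)d\nu$ for all $\nu\in\MM_p^0(\phi)$. The helicity is equal to $\link(\mu^+,\mu^-)$.
\end{lemma}

\begin{proof}
The weak unstable foliation is $\Class^1$. Up to a bounded density, $\mu^+$ is locally the product of the area on its plaques with a transverse Gibbs measure. The latter gives mass $O(r^\kappa)$ to intervals of length $r$, for some $\kappa>0$ (see \cite[Lemma 3.5]{Asaoka}). So $\mu^+$ gives mass $O(r^{2+\kappa})$ to balls of radius $r$.

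Let $\alpha$ be the primitive given by Hodge theory. It is obtained from $\iota_X\mu^+$ by a pseudodifferential operator of order $-1$, so it has the required wavefront set. The kernel of this operator is $O(\mathrm{dist}^{-2})$ and its gradient is $O(\mathrm{dist}^{-3})$. By the bound on balls, $\alpha$ is H\"older. Its mollifications converge uniformly and in H\"ormander's topology, so the pairing with $\mu^-$ is an ordinary integral.

By continuity and density, it remains to prove the formula for $\nu=\Leb_\Gamma$. Take Thom forms whose supports shrink to $\Gamma$. Changing only $F$ in \eqref{eqBeta}, we get primitives $\beta_n$ of the corresponding forms $\tau_\Gamma^n$. Outside $\Gamma$ they converge to a form $\beta_\infty$ as in Theorem \ref{thmMarty}(1). The functions $\beta_n(X)$ are uniformly bounded, because $d\theta(X)$ is bounded. Since $\mu^+$ does not charge $\Gamma$, we obtain
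$$\link(\mu^+,\Leb_\Gamma)=\lim_n\int\beta_n(X)d\mu^+=\lim_n\int\alpha\wedge\tau^n_\Gamma=\int_\Gamma\alpha.\qedhere$$
\end{proof}

\section{Inflating periodic orbits}\label{secInflation}

We show that an Anosov 2-form stays Anosov when any positive amount of flux is added along periodic orbits, and we compute the resulting helicity.

\subsection{Linear tubes}

Let $\omega=\iota_XV$ be Anosov, with a Lyapunov form $q$. We say that a tube is \emph{linear} if, for some $\lambda>0$, we have in this tube
$$\omega=dx\wedge dy+\lambda\,d(xy)\wedge dt,\qquad X=\partial_t+\lambda(x\partial_x-y\partial_y),\qquad q(\xi\partial_x+\eta\partial_y)=\xi^2-\eta^2.$$

\begin{lemma}\label{lemLinear}
Let $\omega_0$ be an Anosov 2-form with periodic orbits $\gamma_1,\dots,\gamma_k$. There is a cohomologous form $\omega$, arbitrarily $\Class^1$-close to $\omega_0$, for which the $\gamma_i$ are periodic orbits with disjoint linear tubes, for suitable $V$ and $q$.
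\end{lemma}

\begin{proof}
The construction is local, so we treat one orbit $\gamma$. Parametrize it by $\RR/\ZZ$, and denote by $\pm e^{\lambda}$ its unstable multiplier. Along $\gamma$, choose an unstable vector $e_u$ and a stable vector $e_s$ in the normal bundle, with $\omega_0(e_u,e_s)=1$, which the linearized flow multiplies by $e^{\lambda t}$ and $e^{-\lambda t}$. Take a tube with $\partial_x=e_u$ and $\partial_y=e_s$ along $\gamma$.

If $\omega_0$ restricts to $A\,dx\wedge dy$ on the discs, replace $x$ by $\int_0^xA(t,x',y)dx'$. This respects the identification of the coordinates, and we now have $A=1$. Since $\omega_0$ is closed, it equals $dx\wedge dy+dH\wedge dt$ with $H(t,0)=0$. Its kernel is spanned by $\partial_t+H_y\partial_x-H_x\partial_y$, so $H=\lambda xy+R$ with $R=O(|z|^3)$. Take a radial cutoff $\chi$ equal to 1 near zero, and set
$$\omega=\omega_0-d\big(\chi(z/\epsilon)R\,dt\big).$$
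The correction is $O(\epsilon)$ in the $\Class^1$ norm. We choose $V$ equal to $dt\wedge dx\wedge dy$ near $\gamma$. Then $\omega$ and $X$ have the required form near $\gamma$, and $X$ is Anosov.

Let $q_0$ be a Lyapunov form for $X$, and let $q_1=\xi^2-\eta^2$ near $\gamma$. We have $\dot q_1=2\lambda(\xi^2+\eta^2)$. Take a function $\chi_0$ with values in $[0,1]$, equal to 1 on $(-\infty,-2]$ and to 0 on $[-1,+\infty)$. Set $\chi_1=\chi_0(\epsilon'\log|z|)$ and $q=(1-\chi_1)q_0+\chi_1q_1$. Since $|X\log|z||\leq\lambda$, we have
$$\dot q=(1-\chi_1)\dot q_0+\chi_1\dot q_1+O(\epsilon').$$
So $q$ is a Lyapunov form for small $\epsilon'$. It equals $q_1$ on a smaller tube.
\end{proof}

The orbit equivalence between $\omega_0$ and $\omega$ given by structural stability sends each $\gamma_i$ to itself.

\subsection{The inflated flows}

Fix $\omega=\iota_XV$ with linear tubes around $\gamma_1,\dots,\gamma_k$, and Thom forms $\tau_i$ in these tubes. For $a\in[0,+\infty)^k$, we define
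$$\omega_a=\omega+\sum_ia_i\tau_i.$$
We identify $a$ with the positive multi-orbit $\sum a_i\gamma_i$. Denote by $\rho_a$ the function equal to $1+a_if(|z|^2)$ in the $i$-th tube and to 1 elsewhere, and set $V_a=\rho_aV$. Then $\omega_a=\iota_{X_a}V_a$, where $X_a=X$ outside the tubes and
$$X_a=\partial_t+\frac{\lambda}{\rho_a}(x\partial_x-y\partial_y)$$
inside them. The following computation is essentially the one of Katok \cite{Katok}.

\begin{proposition}\label{propAnosov}
For every $a\in[0,+\infty)^k$, the vector field $X_a$ is Anosov and is orbit equivalent to $X$.
\end{proposition}

\begin{proof}
Define $q_a$ on $TM/\RR X_a$ by $q_a=q$ outside the tubes, and by $q_a(\xi\partial_x+\eta\partial_y)=\xi^2-\eta^2$ inside them. The two definitions agree outside the supports of the $\tau_i$. So $q_a$ is smooth and indefinite, and we only need to check that $\dot q_a>0$ in a tube.

Write $1/\rho_a=\varpi(x^2+y^2)$. We have $\varpi>0$, and $\varpi'\geq0$ since $f$ is non-increasing. The linearized flow preserves $\ker dt$, where it is given by
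$$\dot\xi=\lambda\varpi\xi+2\lambda\varpi'x(x\xi+y\eta),\qquad\dot\eta=-\lambda\varpi\eta-2\lambda\varpi'y(x\xi+y\eta).$$
Therefore
$$\dot q_a=2\lambda\varpi\,(\xi^2+\eta^2)+4\lambda\varpi'\,(x\xi+y\eta)^2$$
is positive definite, and $X_a$ is Anosov by Lemma \ref{lemLyap}. The path $s\mapsto X_{sa}$ joins $X$ to $X_a$ among Anosov vector fields.
\end{proof}

The class of $\omega_a-\omega$ is Poincar\'e dual to $\sum a_i[\gamma_i]$. For a homologically full flow, every real homology class is of this form for suitable orbits and $a_i\geq0$. Starting from Theorem \ref{thmAsaoka} and Lemma \ref{lemLinear}, we recover a result of \cite{Marty}.

\begin{lemma}\label{lemExact}
A transitive and homologically full Anosov flow is represented by an exact Anosov 2-form.\qed
\end{lemma}

\begin{proposition}\label{propQuadratic}
Suppose that $\omega=d\alpha$, and let $\Gamma=\sum a_i\gamma_i$ be positive and null-homologous. Then for $s\geq0$, the form $\omega_{s\Gamma}$ is exact and
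$$\HH(\omega_{s\Gamma})=\HH(\omega)+2s\int_M\alpha\wedge\tau_\Gamma+s^2\slk(\Gamma).$$
\end{proposition}

\begin{proof}
Let $\beta$ be a primitive of $\tau_\Gamma$. Expanding $\int(\alpha+s\beta)\wedge(\omega+s\tau_\Gamma)$ and using Stokes' theorem, we are left to prove $\int\beta\wedge\tau_\Gamma=\slk(\Gamma)$. Equation \eqref{eqBeta} gives
$$\int_M\beta\wedge\tau_\Gamma=\sum_ia_ic_i.$$
Draw $\gamma_i^s$ in $\{x=0\}$, inside the tube and outside the support of $\tau_i$. There $d\theta$ vanishes on $\gamma_i^s$, so $\int_{\gamma_i^s}\beta=c_i$. For a 2-chain $S$ bounded by $\Gamma^s$, we get
$$\sum_ia_ic_i=\int_{\Gamma^s}\beta=\int_S\tau_\Gamma.$$
The last integral is the algebraic intersection of $S$ with $\Gamma$, which is $\slk(\Gamma)$.
\end{proof}

\section{Volume preserving flows}

We prove the first half of Theorem \ref{thmC}, and then Theorems \ref{thmA} and \ref{thmE}.

\subsection{The self-linking criterion}

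\begin{proof}[Proof of Theorem \ref{thmC}(1)]
Suppose that $\slk(\Gamma_-)<0<\slk(\Gamma_+)$. By Lemmas \ref{lemExact} and \ref{lemLinear}, the flow is represented by an exact form $\omega$ with linear tubes around all the orbits of $\Gamma_-$ and $\Gamma_+$. By Proposition \ref{propQuadratic}, for large $s$ we have
$$\HH(\omega_{s\Gamma_-})<0<\HH(\omega_{s\Gamma_+}).$$
The segment between these two forms consists of exact forms $\omega_a$ with $a\in[0,+\infty)^k$. They all represent $\phi$, by Proposition \ref{propAnosov}. The helicity is continuous on the segment, so it vanishes somewhere.

Conversely, suppose that an exact form $\omega=\iota_XV$ represents $\phi$ and satisfies $\HH(\omega)=0$. Take a 1-form $\beta$ with $\beta(X)=1$. For small $\epsilon\in\RR$, the form $\omega+\epsilon\,d\beta$ represents $\phi$ too, and its helicity is $2\epsilon\int V+O(\epsilon^2)$. So both signs occur. By Lemma \ref{lemHel} and Theorem \ref{thmMarty}(2), the function $\mu\mapsto\link(\mu,\mu)$ takes both signs on $\MM^0_p(\phi)$. By continuity and density, $\slk$ takes both signs on null-homologous positive multi-orbits.
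\end{proof}

\subsection{Flows which are not $\RR$-covered}

\begin{proposition}\label{propMinimax}
Let $\phi$ be a transitive and homologically full Anosov flow which is not positively skewed. Then $\slk(\Gamma)<0$ for some null-homologous positive multi-orbit $\Gamma$.
\end{proposition}

\begin{proof}
The set $K=\MM^0_p(\phi)$ is non-empty, compact and convex. The linking number is continuous on $K\times K$ and affine in each variable. The minimax theorem \cite{Sion} and Theorem \ref{thmMarty}(5) give
$$\min_{\nu\in K}\max_{\mu\in K}\link(\mu,\nu)=\max_{\mu\in K}\min_{\nu\in K}\link(\mu,\nu)\leq0.$$
So there is $\nu\in K$ with $\link(\mu,\nu)\leq0$ for all $\mu\in K$. In particular $\link(\nu,\nu)\leq0$. By Lemma \ref{lemNondeg}, some $\mu\in K$ satisfies $\link(\mu,\nu)<0$. For $\nu_\epsilon=(1-\epsilon)\nu+\epsilon\mu$, we have
$$\link(\nu_\epsilon,\nu_\epsilon)\leq2\epsilon(1-\epsilon)\link(\mu,\nu)+\epsilon^2\link(\mu,\mu),$$
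which is negative for small $\epsilon>0$. We conclude by approximating $\nu_\epsilon$ with Theorem \ref{thmMarty}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The flow is not skewed, so Proposition \ref{propMinimax} applies for both orientations of $M$. Reversing the orientation changes the sign of $\slk$. Hence $\slk$ takes both signs, and Theorem \ref{thmC}(1) applies.
\end{proof}

\subsection{Finite covers}

We use the following theorem of Sun \cite{Sun}: a closed oriented 3-manifold with positive simplicial volume has a finite cover which maps with degree one onto any given closed oriented 3-manifold. We pull back from the torus a Beltrami field of long wavelength, which is small but has large helicity.

\begin{proof}[Proof of Theorem \ref{thmE}]
Represent $\phi$ by $\omega=d\alpha$. After lifting to a finite cover, we can assume that there is a smooth map $(x,y,z)\colon M\to(\RR/2\pi\ZZ)^3$ of degree one. For $n\geq1$, let $M_n\to M$ be a connected finite cover on which $z$ lifts to $\RR/2\pi n\ZZ$, and denote by $N_n$ its degree. On $M_n$, define
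$$\beta^\pm=\sin(z/n)\,dx\pm\cos(z/n)\,dy,\qquad\omega^\pm=\omega+n^{3/4}d\beta^\pm.$$
For the lift of a fixed metric, the $\Class^1$ norm of $d\beta^\pm$ is $O(1/n)$. So the segment $[\omega^-,\omega^+]$ is at $\Class^1$ distance $O(n^{-1/4})$ from $\omega$. View a Lyapunov form of $\omega$ as a quadratic form on a fixed plane field transverse to the flow. The condition $\dot q>0$ is then pointwise and $\Class^1$-open, uniformly in the cover. Hence for large $n$, all forms in the triangle spanned by $\omega,\omega^-,\omega^+$ are Anosov, and they represent the lift of $\phi$.

We have $\beta^\pm\wedge d\beta^\pm=\pm\frac1n\,dx\wedge dy\wedge dz$. It follows that
$$\frac1{N_n}\HH(\omega^\pm)=\int_M\alpha\wedge\omega+O(n^{-1/4})\pm(2\pi)^3n^{1/2}.$$
For large $n$ these two numbers have opposite signs, so the helicity vanishes on the segment.
\end{proof}

Applied to the Reeb-Anosov flows of Foulon and Hasselblatt \cite{FoH} on hyperbolic manifolds, this gives a second proof of Corollary \ref{corB}.

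\section{Dissipative flows}

We prove the second half of Theorem \ref{thmC}. We keep the notation of Section \ref{secInflation}, with $\omega$ exact, and denote by $\phi$ the flow of $X$. Fix $\delta>0$, small compared with the radii of the linear tubes, with the expansivity constant of $\phi$ and with the size of its local product structure. We take the Thom forms supported in the interior of the union $T$ of the sub-tubes $\{|z|\leq r\}$, where $r>0$ is chosen below.

\subsection{Admissible vector fields}

A $\Class^1$ vector field $Y$ is said to be \emph{admissible} if $Y=X$ outside $T$ and $dt(Y)=1$ on $T$. The vector fields $X_a$ are admissible.

\begin{lemma}\label{lemShadow}
Suppose that $r$ is small enough. For every admissible $Y$, there is a continuous map $h_Y\colon M\to M$, $\delta$-close to the identity, which sends each orbit of $Y$ onto an orbit of $\phi$, traveled with speed in $[\frac12,2]$. If $Y$ is joined to $X$ by a path of admissible Anosov vector fields, then $h_Y$ is an orbit equivalence.
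\end{lemma}

\begin{proof}
Denote by $\psi$ the flow of $Y$. For $0\leq t\leq1$, the points $\psi_t(p)$ and $\phi_t(p)$ coincide until they meet $T$. Afterward they have the same first coordinate in the tube, and both satisfy $|z|\leq e^\lambda r$. So they are at distance $O(r)$, independently of $Y$.

The shadowing theorem \cite[Chapter 5]{FH} gives a continuous map $g$ and a continuous cocycle $A$ with $g(\psi_t(p))=\phi_{A(p,t)}(g(p))$. When $r$ is small, $g$ is close to the identity and $A(p,t)$ is close to $t$ for $0\leq t\leq1$. Set $h_Y(p)=\phi_{B(p)}(g(p))$ with $B(p)=\int_0^1(A(p,t)-t)dt$. Then $t\mapsto h_Y(\psi_t(p))$ travels along $\phi$ with speed $A(\psi_t(p),1)$, which is close to 1.

Let $Y$ and $Y'$ be two nearby points of a path of admissible Anosov vector fields. Let $e$ be an orbit equivalence from $Y'$ to $Y$, close to the identity. By expansivity, $h_Y\circ e$ and $h_{Y'}$ differ by a small shift along $\phi$. So in the universal cover, $h_Y$ is bijective on the set of orbits if and only if $h_{Y'}$ is. This property holds for $X$, hence along the whole path. Since $h_Y$ is increasing on each orbit, it is then a homeomorphism.
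\end{proof}

Write $h_a=h_{X_a}$, and denote by $m_a\in\MM_p(\phi)$ the probability measure proportional to $\Theta_{h_a}(V_a)$. Since $\omega$ is exact, $[m_a]$ is a positive multiple of $\sum a_i[\gamma_i]$.

\begin{lemma}\label{lemLimit}
Let $\Gamma=\sum a_i\gamma_i$ be positive and non-zero. When $s$ tends to $+\infty$, the measure $m_{s\Gamma}$ converges to the probability measure proportional to $\Leb_\Gamma$.
\end{lemma}

\begin{proof}
The measures $V_{s\Gamma}/s$ converge to $\sum a_i\,dt\wedge\tau_i$ in total variation. Fix a continuous function $G$ and a large $L$, and apply \eqref{eqTheta}. The inner average is bounded by $2\sup|G|$.

Take a point $p$ where $a_i\tau_i\neq0$. Near $p$ the function $1/\rho_{s\Gamma}$ tends to zero. So for large $s$, the orbit of $p$ under $X_{s\Gamma}$ stays in $T$ during the time $L$. Its image by $h_{s\Gamma}$ is an arc of $\phi$ of duration $L+O(1)$, contained in the $i$-th linear tube. Such an arc spends a bounded time outside any given neighborhood of $\gamma_i$, and $\gamma_i$ has period 1. So the inner average differs from $\int G\,d\Leb_{\gamma_i}$ by an error which tends to zero with $1/L$, uniformly. Letting $s$ and then $L$ tend to infinity, we see that $\Theta_{h_{s\Gamma}}(V_{s\Gamma})/s$ converges to $\Leb_\Gamma$.
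\end{proof}

\subsection{Crossing two inflated flows}

Denote by $\FF^s_a$ and $\FF^u_a$ the weak stable and unstable foliations of $X_a$. Their tangent planes are $\Class^1$ jointly in the point and in $a$. This is the usual consequence of the $\Class^1$ section theorem \cite{HPS} in dimension 3, applied to the family $(X_a)$ seen as one flow.

For any $a,b\in[0,+\infty)^k$, the foliations $\FF^s_a$ and $\FF^u_b$ are transverse. Indeed, outside the supports of the $\tau_i$, both are tangent to $X$, and they give a $q$-negative and a $q$-positive line in $TM/\RR X$. In a tube, both are transverse to $\ker dt$, and they meet it along a negative and a positive line for $\xi^2-\eta^2$. This also shows that their intersection is transverse to $\ker dt$. So it is spanned by a unique admissible vector field $Y_{a,b}$, which depends continuously on $(a,b)$ in the $\Class^1$ topology. Note that $Y_{a,a}=X_a$.

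\begin{proposition}\label{propCross}
The vector field $Y=Y_{a,b}$ is Anosov, and $h_Y$ is an orbit equivalence. Each periodic orbit of $Y$ has the same unstable multiplier as the corresponding orbit of $X_a$, and the same stable multiplier as the corresponding orbit of $X_b$.
\end{proposition}

\begin{proof}
Let $c(t)$ be an orbit of $Y$, and set $o(t)=h_Y(c(t))$. The path $h_a(c(t))$ lies in a single weak stable leaf of $\phi$, and it stays $2\delta$-close to $o(t)$. Its plaque at time $t$ meets the local strong unstable manifold of $o(t)$ in one point. When $t$ varies, that point follows an orbit of $\phi$, which remains close to $o$ for all times. So the point is $o(t)$. Hence $h_a(c(t))$ lies in the local weak stable manifold of $o(t)$ for all $t$.

Set $o_a=h_a^{-1}\circ o$. It is an orbit of $X_a$, traveled with speed in $[\frac14,4]$. Join $h_a(c(t))$ to $o(t)$ inside the local weak stable manifold, continuously in $t$, and apply $h_a^{-1}$. We get paths from $c(t)$ to $o_a(t)$ in a leaf of $\FF^s_a$. By uniform continuity, each one is covered by a chain of plaques of bounded length. So the linear holonomies of $\FF^s_a$ along $c_{|[0,t]}$ and along $(o_a)_{|[0,t]}$ differ by a factor which is bounded independently of $c$ and $t$. The second one expands exponentially.

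The linearized flow of $Y$ preserves the splitting
$$TM/\RR Y=(T\FF^s_a/\RR Y)\oplus(T\FF^u_b/\RR Y).$$
The second summand is isomorphic to $TM/T\FF^s_a$, on which the flow acts by linear holonomy. So it is uniformly expanded. Symmetrically, the first summand is uniformly contracted, and $Y$ is Anosov.

Lemma \ref{lemShadow} now applies to the path $s\mapsto Y_{sa,sb}$. When $c$ is periodic, the paths above give a free homotopy between $c$ and $o_a$ inside their leaf. So they have the same linear holonomy, which is the unstable multiplier. The stable case is symmetric.
\end{proof}

\subsection{SRB measures}

Consider the admissible vector fields which are joined to $X$ by a path of admissible Anosov vector fields. Denote by $\YY$ the set of those which are smooth or of the form $Y_{a,b}$, with the $\Class^1$ topology.

\begin{lemma}\label{lemSRB}
There are continuous maps $\mu^+,\mu^-\colon\YY\to\MM_p(\phi)$ such that:
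\begin{itemize}
\item for smooth $Y$, the measures $\mu^\pm(Y)$ are proportional to the images by $\Theta_{h_Y}$ of the two SRB measures of $Y$,
\item $\mu^+(Y_{a,b})=m_a$ and $\mu^-(Y_{a,b})=m_b$.
\end{itemize}
\end{lemma}

\begin{proof}
We treat $\mu^+$. For $\nu\in\MM_p(\phi)$, denote by $\Ent(\nu)$ its entropy. Denote by $\Lambda_Y(\nu)$ the integral of the logarithmic unstable expansion rate of $Y$ against $\Theta_{h_Y}^{-1}(\nu)$. The function $\Ent$ is upper semi-continuous. The function $\Lambda_Y$ is continuous, so it is determined by the unstable multipliers of periodic orbits. If $Y_n$ converges to $Y$, the unstable bundles converge uniformly and the orbit equivalences between $Y_n$ and $Y$ converge to the identity. So $\Lambda_{Y_n}$ converges uniformly to $\Lambda_Y$.

By Abramov's formula, $\Theta_{h_Y}$ preserves the entropy, extended homogeneously to positive measures. So for smooth $Y$, the theorem of Bowen and Ruelle \cite{BR} says that exactly one $\nu\in\MM_p(\phi)$ satisfies $\Ent(\nu)\geq\Lambda_Y(\nu)$, and that it corresponds to the SRB measure. For $Y=Y_{a,b}$, Proposition \ref{propCross} gives $\Lambda_Y=\Lambda_{X_a}$. So the inequality again has a unique solution, which is $m_a$. In both cases we define $\mu^+(Y)$ as this solution. The inequality is a closed condition on $(Y,\nu)$ and $\MM_p(\phi)$ is compact, so $\mu^+$ is continuous.
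\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(2)]
Suppose that $\link(\Gamma_-,\Gamma'_-)<0<\link(\Gamma_+,\Gamma_+')$. Choose periodic orbits $\gamma_1,\dots,\gamma_k$, among which all those of these four multi-orbits, such that $[\gamma_1],\dots,[\gamma_n]$ is a basis of $H_1(M)$. Since the flow is homologically full, we can add orbits so that the convex set
$$C=\Big\{a\in(0,+\infty)^k,\ \sum a_i[\gamma_i]=0\Big\}$$
is not empty. By Lemmas \ref{lemExact} and \ref{lemLinear}, we can assume that we are in the setting of this section. The closure of $C$ contains the multiples of our four multi-orbits, and $m_a$ is continuous in $a$. So Lemma \ref{lemLimit} gives $a^\pm,b^\pm\in C$ with $\pm\link(m_{a^\pm},m_{b^\pm})>0$. Let $a(s)$ and $b(s)$ be the affine paths in $C$ with $a(\pm1)=a^\pm$ and $b(\pm1)=b^\pm$.

For $\mu\in\MM_p(\phi)$, denote by $\kappa(\mu)\in\RR^n$ the coordinates of $[\mu]$. The signed measure $P\mu=\mu-\sum_{j\leq n}\kappa_j(\mu)\Leb_{\gamma_j}$ is null-homologous. Define a continuous map $\Phi\colon\YY\to\RR\times\RR^n\times\RR^n$ by
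$$\Phi(Y)=\Big(\link\big(P\mu^+(Y),P\mu^-(Y)\big),\ \kappa(\mu^+(Y)),\ \kappa(\mu^-(Y))\Big).$$
On the cube $Q=[-1,1]\times[-\epsilon,\epsilon]^n\times[-\epsilon,\epsilon]^n$, consider the family
$$Y(s,u,v)=Y_{a(s)+u,\,b(s)+v},$$
where $u$ and $v$ are added to the first $n$ coordinates. The last two components of $\Phi(Y(s,u,v))$ are positive multiples of $u$ and of $v$. For small $\epsilon$, the first component has the sign of $s$ when $s=\pm1$. So on each face of $Q$, the corresponding coordinate of $\Phi\circ Y$ is non-zero and has the sign of that face.

The vector fields $Y(s,u,v)-X$ are tangent to $\ker dt$, and are supported in a fixed compact subset of the interior of $T$. Mollifying their two components, we get a continuous family $Y'(s,u,v)$ of smooth admissible vector fields, as $\Class^1$-close as we want to the first one. Since $Q$ is compact, we can assume that $Y'$ takes values in $\YY$, and that $\Phi\circ Y'$ satisfies the same sign conditions on the faces. By the Poincar\'e--Miranda theorem, $\Phi\circ Y'$ has a zero. The corresponding smooth Anosov flow is orbit equivalent to $\phi$ and its two SRB measures are null-homologous. Its helicity is zero by Lemma \ref{lemHel} and Theorem \ref{thmMarty}(2). The same argument, applied to the last $2n$ coordinates on the faces $s=\pm1$, gives flows with positive and with negative helicity.

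Conversely, let $\psi$ be a smooth Anosov flow with zero helicity, orbit equivalent to $\phi$ and generated by $Z$. Denote by $\mu^\pm$ its SRB measures, and take $\alpha$ as in Lemma \ref{lemHel}. Suppose that $\link(\Gamma,\Gamma')$ does not take both signs, say that it is non-negative. By density, $\int\alpha(Z)d\nu=\link(\mu^+,\nu)$ is non-negative on $\MM^0_p(\psi)$, and it vanishes at $\nu=\mu^-$. The function
$$e\longmapsto\min\Big\{\int\alpha(Z)d\nu,\ \nu\in\MM_p(\psi),\ [\nu]=e\Big\}$$
is convex and vanishes at $0\in H_1(M)$. It is defined on a neighborhood of $0$, since the flow is homologically full. A subgradient at $0$ gives a closed 1-form $\beta$ such that the H\"older function $G=(\alpha+\beta)(Z)$ has non-negative integral for all $\nu\in\MM_p(\psi)$.

By Lopes and Thieullen \cite{LT}, such a function is the sum of a coboundary and of a non-negative continuous function. The measure $\mu^-$ has full support and $\int G\,d\mu^-=0$, so $G$ is a coboundary. Hence $\link(\mu^+,\nu)=0$ for all $\nu\in\MM^0_p(\psi)$. This contradicts Lemma \ref{lemNondeg}.
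\end{proof}

\section{Geodesic flows}

Let $\Sigma$ be a closed oriented hyperbolic surface, with area form $dA$. We orient $M=T^1\Sigma$ so that the Liouville contact form is positive. The projection to $\Sigma$ is an isomorphism on $H_1(\cdot,\RR)$.

Let $\Gamma=\sum a_i\gamma_i$ be a null-homologous multi-orbit, and denote by $c=\sum a_ic_i$ its projection. There is a unique function $w$ with mean zero, locally constant outside $c$, which increases by $a_i$ when one crosses $c_i$ from right to left. Seen as a 2-chain, it has boundary $c$. We call $w$ the \emph{winding function} of $\Gamma$.

The next formula makes the sign of the self-linking number visible. Similar formulas on the flat torus are due to Dehornoy \cite{Deh15} and Boulanger \cite{Boulanger}. Dang and Rivi\`ere \cite{DR} computed these linking numbers using constructible functions.

\begin{proposition}\label{propFormula}
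Let $\Gamma$ and $\Gamma'$ be null-homologous multi-orbits, with winding functions $w$ and $w'$. Then
$$2\pi\link(\Gamma,\Gamma')=\sum_pa_pa'_p\,(\pi-\angle_p)+\int_\Sigma ww'\,dA.$$
The sum is over the transverse crossings $p$ of a branch of $c$ with a branch of $c'$. The numbers $a_p,a'_p$ are the coefficients of the two branches, and $\angle_p\in(0,\pi)$ is the angle between their velocities.
\end{proposition}

\begin{proof}
We build a primitive of the current dual to $\Gamma$. Forms on $\Sigma$ are pulled back to $M$ without change of notation. Denote by $\vartheta$ the connection form, which satisfies $d\vartheta=dA$ in curvature $-1$. Denote by $\delta_i$ the current dual to $c_i$, so that $dw=\sum a_i\delta_i$. Since $w$ is bounded and has mean zero, there is a continuous 1-form $\beta$ on $\Sigma$ with $d\beta=w\,dA$. We have
$$d(w\vartheta-\beta)=dw\wedge\vartheta.$$
On the immersed torus above $c_i$, denote by $\theta_i\in(0,2\pi)$ the angle from the velocity of $c_i$. Since $c_i$ is a geodesic, $d\theta_i=\vartheta$ on this torus outside $\gamma_i$. The function $\pi-\theta_i$ jumps by $2\pi$ across $\gamma_i$. So
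$$d\big((\pi-\theta_i)\delta_i\big)=\delta_i\wedge\vartheta+2\pi\,\delta_{\gamma_i},$$
where $\delta_{\gamma_i}$ is the current dual to $\gamma_i$. To check its sign, take positive coordinates $(x,y)$ in which $c_i$ is the oriented $x$-axis. The jump term is $2\pi$ times a Dirac mass on $\{y=\theta_i=0\}$ times $d\theta_i\wedge dy$, and the contact volume along $\gamma_i$ is a positive multiple of $dx\wedge d\theta_i\wedge dy$. It follows that the current
$$\sigma=\sum_ia_i(\pi-\theta_i)\delta_i-w\vartheta+\beta$$
satisfies $d\sigma=2\pi\sum a_i\delta_{\gamma_i}$.

Let $\Gamma'_\epsilon$ be obtained from $\Gamma'$ by parallel transport over a small distance $\epsilon$ to the left. This direction is never in the weak stable plane, so it defines the same framing as the stable direction. The cycle $\Gamma'_\epsilon$ is disjoint from $\Gamma$ and its projection is transverse to $c$. By Stokes' theorem, $2\pi\link(\Gamma,\Gamma')=\int_{\Gamma'_\epsilon}\sigma$.

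Let $\epsilon$ tend to zero. A crossing from right to left has $\theta_i=\angle_p$ and contributes $a_pa'_p(\pi-\theta_i)$. A crossing from left to right has $\theta_i=2\pi-\angle_p$ and contributes $-a_pa'_p(\pi-\theta_i)$. Both are equal to $a_pa'_p(\pi-\angle_p)$. The integral of $w\vartheta$ tends to zero, since $\vartheta$ vanishes along orbits. The integral of $\beta$ tends to $\int_{c'}\beta=\int w'w\,dA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
The geodesic flow is transitive and homologically full. By Proposition \ref{propFormula}, we have $\slk(\Gamma)\geq0$ for every null-homologous positive multi-orbit. So Theorem \ref{thmC}(1) excludes volume preserving flows with zero helicity.

Let $\gamma$ and $\bar\gamma$ be the two orbits above a simple closed geodesic which separates $\Sigma$ into pieces of Euler characteristics $\chi_1$ and $\chi_2$. There is no crossing, and the two winding functions are opposite. So
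\begin{equation}\label{eqSep}
\link(\gamma,\gamma)=-\link(\gamma,\bar\gamma)=\frac{\chi_1\chi_2}{|\chi_1+\chi_2|}>0.
\end{equation}
The linking number thus takes both signs, as Dehornoy \cite{Deh15} already observed in genus two. Theorem \ref{thmC}(2) gives a flow with zero helicity, which is necessarily dissipative.
\end{proof}

\begin{example}\label{exSurgery}
Take $\gamma$ as in \eqref{eqSep}, and write $s=\slk(\gamma)$. Denote by $m$ its meridian and by $\ell$ its stable longitude, so that $\ell=sm$ in $H_1(M\setminus\gamma)$. Perform the Goodman--Fried surgery whose new meridian is $m'=m+n\ell$. Since the geodesic is simple, the new Anosov flow is positively skewed for every $n\in\ZZ$ \cite[Theorem 1]{BI}. By Theorem \ref{thmMarty}, it is orbit equivalent to a Reeb flow, and it has a null-homologous positive multi-orbit with positive self-linking number.

In the new basis we have $(1+ns)\ell=sm'$. So for $n<-1/s$, the core of the surgery is null-homologous, with self-linking number $s/(1+ns)<0$. By Theorem \ref{thmC}(1), this Reeb-Anosov flow on a graph manifold is orbit equivalent to a volume preserving Anosov flow with zero helicity. In genus two we have $s=1/2$, and every $n\leq-3$ works.
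\end{example}

\end{document}
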